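\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diam}{diam}

\title{Minimal surfaces bounded by two convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal surfaces, convex curve conjecture, Morse--Rad\'o theory,
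minimax values.}
\subjclass[2020]{53A10 (49Q05, 53C42).}

\begin{document}

\begin{abstract}
We prove Meeks' convex curve conjecture: a compact connected minimal surface in
$\R^3$ bounded by two convex Jordan curves in parallel planes is an annulus. The
same holds for every extremal pair of convex planar curves, as conjectured by
Meeks and White. No symmetry, stability or smoothness of the boundary is assumed.

The proof compares two counts of pairs of homology classes, ordered by their
minimax heights in a given direction. A Morse--Rad\'o argument bounds the number
of pairs from above in each direction. On the other hand, the heights are
subharmonic functions of the direction, and this bounds the average number from
below. In positive genus the two bounds are incompatible.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected surface with nonempty boundary, not necessarily
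orientable, and let $\Sigma$ be its interior. A continuous map $X:M\to\R^3$ is a
\emph{minimal surface bounded by $\Gamma$} if it sends $\partial M$
homeomorphically onto $\Gamma$ and, for some conformal structure on $\Sigma$, it
is weakly conformal and satisfies
\begin{equation}\label{eq:min}
\Delta X=0\quad\text{on }\Sigma .
\end{equation}
Branch points and self-intersections are allowed. We call the surface
\emph{embedded} if $X$ is injective on $M$ and has no branch points in $\Sigma$.
In that case we identify $M$ with its image.

This paper concerns the topology of $M$ when $\Gamma$ consists of two convex
curves. By a convex curve we mean the boundary of a two-dimensional compact
convex subset of a plane.

\begin{Definition}
Two disjoint convex curves $\Gamma_0,\Gamma_1\subset\R^3$, lying in different
planes, form an extremal pair if $\Gamma_0\cup\Gamma_1$ is contained in the
boundary of its convex hull.
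\end{Definition}

The basic case is that of two parallel planes. Shiffman \cite{Shi56} showed in
1956 that a minimal \emph{annulus} with such a boundary meets each intermediate
plane in a convex curve. In 1978 Meeks \cite{Mee78} conjectured that no other
topological type can occur. This is known as the convex curve conjecture, see
\cite{MP12}. Meeks and White \cite{MW91,MW93} proved that a smooth extremal pair
bounds at most two minimal annuli, and they extended the conjecture to extremal
pairs.

Several special cases have been established. Schoen \cite{Sch83} treated curves
which share two planes of symmetry perpendicular to the boundary planes. Ros
\cite{Ros96} treated the case in which one curve is a perpendicular translate of
the other. When the two planes are very close, Pearlstein \cite{Pea99} excluded
stable surfaces of positive genus, and Traizet \cite{Tra10} obtained
non-existence results for surfaces of bounded genus. Ekholm, White and Wienholtz
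\cite{EWW02} proved that a counterexample would have to be embedded. Recently,
Tkachev \cite{Tka26} studied the problem by means of the support functions of the
planar sections.

Our main result settles the conjecture in both forms.

\begin{Theorem}\label{main}
Every compact connected minimal surface bounded by an extremal pair of convex
curves is an embedded annulus. In particular, two convex curves in distinct
parallel planes bound no compact minimal surface of positive genus.
\end{Theorem}

Thus Shiffman's theorem holds without its topological hypothesis. Moreover, the
description of the minimal annuli in \cite{MW91} becomes a list of all the
connected solutions of this Plateau problem.

\begin{Corollary}\label{cor}
Let $\Gamma$ be the union of two smooth convex curves in distinct parallel
planes. Then $\Gamma$ bounds at most two compact connected minimal surfaces. If
there are two, then one is a stable annulus and the other is an unstable annulus.
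\end{Corollary}

Theorem \ref{main} rests on an inequality which holds for arbitrary boundaries.
Let $H=H_1(\Sigma;\Z_2)$. Given $A\in H\otimes H$ and $v\in\sph^2$, we define in
Section \ref{sec:heights} a number $w_A(v)$. For $A=x\otimes y$, the condition
$w_A(v)\le0$ says that $x$ can be represented below $y$ in the direction $v$, up
to an arbitrarily small overlap. The tensors which satisfy this condition form a
linear subspace.

\begin{Theorem}\label{average}
Let $M\subset\R^3$ be a compact connected embedded minimal surface, and let $\A$
be a linear subspace of $H\otimes H$. Denote by $m(v)$ the codimension in $\A$ of
$\{A\in\A:w_A(v)\le0\}$. Then
\begin{equation}\label{eq:average}
\frac1{4\pi}\int_{\sph^2}m(v)\,dv\ \ge\ \frac12\dim\A .
\end{equation}
\end{Theorem}

If $M$ has genus $g$ and is bounded by an extremal pair, we find a subspace $\A$
of dimension $g(g+1)$ such that $m\le g(g+1)/2$ everywhere, and $m\le g(g-1)/2$
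on a nonempty open set. This forces $g=0$.

A related count, direction by direction, appears in the work of Gama, Mart\'in and M\o ller \cite{GMM22}
on translating solitons in slabs. Using the Morse--Rad\'o theory of Hoffman,
Mart\'in and White \cite{HMW23}, they bound the number of critical points of
$p\mapsto\ip pv$ by the topology and the number of wings. They do so for a whole
circle of directions $v$, and obtain rigidity by following the critical points as
$v$ varies. Here $v$
ranges over the sphere. In positive genus each direction has many critical
points, so we keep track of them through the homology classes which they create.

Some further ingredients have a history of their own. Minimax values of homology
classes go back to Lusternik and Schnirelmann; see \cite{Vit92} for their formal
properties, and \cite{TMB14} for the homology of sublevel sets of all linear
functions. Subtracting points of minimal surfaces which have parallel normals is
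the operation studied by Rosenberg and Toubiana \cite{RT88}. Sums over pairs of
points with equal normals also occur in Bi's proof of the Scherk uniqueness
conjecture \cite{Bi26}. When $\dim\A=1$, inequality \eqref{eq:average} reduces to
the eigenvalue comparison with a hemisphere used by Barbosa and do Carmo
\cite{BdC76}. For general $\A$ we use the contact set method of Alexandrov,
Bakelman and Pucci \cite{CC95}, with the comparison functions of the reflector
problem \cite{Wan04}.

\section{Examples and notation}

\subsection*{Two boundary curves}
Two coaxial circles bound two, one or no pieces of catenoids, according to their
distance. Hence the bound in Corollary \ref{cor} is attained.

\subsection*{Three boundary curves}
There are complete embedded minimal surfaces of every positive genus with three
horizontal catenoidal ends, see \cite{HK97}. Cutting off the ends by distant
horizontal planes leaves a compact minimal surface bounded by three convex
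curves. So the number of curves in Theorem \ref{main} matters.

\subsection*{Notation}
All homology and cohomology groups have coefficients in $\Z_2$. In particular
$H=H_1(\Sigma)=H_1(M)$ and $H\otimes H$ are finite sets. For $v\in\R^3$ we put
\[
f_v(p):=\ip pv .
\]
The (outer) area of a set $V\subseteq\sph^2$ is written $|V|$.

\section{Preliminaries and Background}

We record here the two standard facts on which the later sections depend.

\subsection{Embeddedness}
The density $\Theta(M,p)$ of a minimal surface at $p\notin\Gamma$ is the number
of preimages of $p$, where a branch point of order $k$ counts $k+1$ times.

\begin{Theorem}[Ekholm, White, Wienholtz {\cite[Section 1]{EWW02}}]\label{EWW}
If a compact minimal surface has rectifiable boundary $\Gamma$ and
$p\notin\Gamma$, then $2\pi\,\Theta(M,p)$ is at most the length of the radial
projection of $\Gamma$ to the unit sphere centered at $p$.
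\end{Theorem}

The following consequence is essentially in \cite[Section 6]{EWW02}.

\begin{Lemma}\label{embedded}
Let $X:M\to\R^3$ be a minimal surface bounded by an extremal pair. Let $B$ be the
convex hull of $\Gamma_0\cup\Gamma_1$, and let $P_i$ be the plane of $\Gamma_i$.
Then $P_0$ and $P_1$ are supporting planes of $B$, the set $X(\Sigma)$ lies in
the interior of $B$, and the surface is embedded.
\end{Lemma}

\begin{proof}
Suppose that $P_0$ meets the interior of $B$. Then $P_0\cap\partial B$ is a
Jordan curve containing $\Gamma_0$, so it equals $\Gamma_0$. The connected set
$\Gamma_1\subset\partial B$ therefore lies on one side of $P_0$, and so does $B$.
This is a contradiction. The same argument applies to $P_1$.

Since $\Gamma$ is not planar, \eqref{eq:min} and the strong maximum principle put
$X(\Sigma)$ in the interior of $B$. So a point $p\in X(\Sigma)$ lies in neither
plane. The radial projection of $\Gamma_i$ from $p$ is then a convex spherical
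curve in an open hemisphere, and its length is less than $2\pi$. By Theorem
\ref{EWW} we have $\Theta(M,p)<2$. Hence $p$ has a single preimage, which is not
a branch point.
\end{proof}

\subsection{Filtrations}

\begin{Definition}
A filtration on a finite-dimensional $\Z_2$-vector space $V$ is a function
$c:V\to\R\cup\{-\infty\}$ such that $c(x)=-\infty$ exactly when $x=0$, and
\begin{equation}\label{eq:ultra}
c(x+y)\le\max\{c(x),c(y)\}.
\end{equation}
A basis $\{x_i\}$ is adapted to $c$ if
$c\big(\sum_{i\in J}x_i\big)=\max_{i\in J}c(x_i)$ for every nonempty set $J$ of
indices.
\end{Definition}

Equality holds in \eqref{eq:ultra} whenever $c(x)\ne c(y)$. The sets $\{c\le s\}$
form a finite increasing chain of subspaces, and extending a basis step by step
along this chain produces an adapted basis. For an adapted basis,
\begin{equation}\label{eq:dim}
\dim\{c<s\}=\#\{i:c(x_i)<s\}.
\end{equation}

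\section{The heights of homology classes}\label{sec:heights}

In Sections \ref{sec:heights}--\ref{sec:average}, $M\subset\R^3$ is any compact
connected embedded minimal surface. Nothing is assumed about the shape or the
regularity of $\partial M$.

For a continuous function $F:\Sigma\to\R$ which is bounded below, and for
$x\in H$, we set
\[
c(x,F):=\inf\{s:\ x\text{ is represented by a cycle in }\{F<s\}\}.
\]
This is a filtration on $H$. For $x\neq0$ it satisfies
$|c(x,F)-c(x,G)|\le\sup|F-G|$. Given two such functions and $A\in H\otimes H$, we
set
\[
c(A,F,G):=\min\Big\{\max_k\big(c(x_k,F)+c(y_k,G)\big)\ :\
A=\sum_kx_k\otimes y_k\Big\}.
\]
The minimum is taken over finitely many values, and it defines a filtration on
$H\otimes H$.

\begin{Definition}
The height of $A\in H\otimes H$ in the direction $v\in\R^3$ is
\[
w_A(v):=c(A,f_v,f_{-v}).
\]
\end{Definition}

For $A\ne0$, the function $w_A$ is Lipschitz and positively homogeneous of degree
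one. Minimality gives it the following additional property.

\begin{Proposition}\label{subharmonic}
If $A\neq0$, then $w_A$ is subharmonic on $\R^3$. Consequently
\begin{equation}\label{eq:sub}
\Delta_{\sph^2}w_A+2w_A\ge0\quad\text{on }\sph^2
\end{equation}
in the sense of distributions.
\end{Proposition}

\begin{proof}
We remove the boundary from the problem by a penalization. By Greene and Wu
\cite{GW75}, every noncompact connected Riemannian manifold carries a smooth
proper function $\varphi\ge0$ with $\Delta\varphi>0$. Fix such a function on
$\Sigma$, with the induced metric. For $\delta>0$ put
\begin{equation}\label{eq:F}
F_v(p):=f_v(p)+\delta\big(|p|^2+\varphi(p)\big),\qquad
w^\delta(v):=c(A,F_v,F_{-v}).
\end{equation}
Cycles are compact, so $w^\delta$ decreases to $w_A$ as $\delta\searrow0$. It
therefore suffices to show that the Lipschitz function $w^\delta$ is subharmonic
for each fixed $\delta$.

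Each $F_v$ is proper and bounded below, and $\Delta F_v>0$. We call $v$
\emph{regular} if $F_v$ and $F_{-v}$ are Morse functions. Their critical points
then have index $0$ or $1$. Since $v\mapsto df_v(p)$ maps onto $T_p^*\Sigma$ for
every $p$, almost every $v$ is regular, by Sard's theorem.

\begin{Claim}\label{cl:saddle}
Let $v_0$ be regular and write $F=F_{v_0}$. To each saddle point $p$ of $F$ one
can associate a linear form $\xi_p:H\to\Z_2$, and a smooth function $h_p$ near
$v_0$ with $h_p(v_0)=F(p)$ and $\Delta h_p(v_0)>0$, so that the following hold.
\begin{enumerate}[\upshape(a)]
\item If $\xi_p(x)\ne0$, then for all $v\in\R^3$,
\[
c(x,F_v)\ge F(p)+\ip{v-v_0}{p}-\frac{|v-v_0|^2}{4\delta}.
\]
\item If $\xi_p(x)\ne0$, then $c(x,F_v)\ge h_p(v)$ for all $v$ near $v_0$.
\item For each $x\ne0$ there is a saddle point $p$ with $F(p)=c(x,F)$ and
$\xi_p(x)\ne0$.
\end{enumerate}
\end{Claim}

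To prove the claim, consider $G(q):=F(q)-\delta|q-p|^2$. This is the sum of
$\delta\varphi$ and an affine function of $q$. So $G$ is proper and bounded
below, $\Delta G>0$, and $dG(p)=0$. In particular $\Hess G(p)$ is positive in
some direction. Take a short smooth arc $\sigma$ tangent to that direction, with
$\sigma(0)=p$ and $G(\sigma(t))>G(p)$ for $t\ne0$.

By the maximum principle, no component of $\{G>G(p)\}$ is relatively compact in
$\Sigma$. As $\{G\le G(p)\}$ is compact, each such component contains an end of
$\Sigma$. We can therefore extend the arc to a proper path $\sigma:\R\to\Sigma$
with $G(\sigma(t))>G(p)$ for all $t\neq0$, that is,
\begin{equation}\label{eq:path}
F(\sigma(t))>F(p)+\delta|\sigma(t)-p|^2\qquad(t\ne0).
\end{equation}
Let $\xi_p(x)$ be the mod $2$ intersection number of $x$ with $\sigma$. If
$\xi_p(x)\ne0$, then every cycle representing $x$ meets $\sigma$, and so
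$c(x,F_v)\ge\min F_v\circ\sigma$. Now (a) follows from \eqref{eq:path} by
completing the square.

For $v$ near $v_0$, let $p(v)$ be the critical point of $F_v$ close to $p$, and
put $h_p(v):=F_v(p(v))$. In a chart around $p$, define
$\sigma_v(t):=\sigma(t)+\chi(t)(p(v)-p)$, where $\chi$ is a cutoff function with
small support which equals $1$ near $0$. Elsewhere let $\sigma_v=\sigma$. The
path $\sigma_v$ defines the same form $\xi_p$. For $v$ close to $v_0$, the
function $F_v\circ\sigma_v$ has a critical point at $0$ and is strictly convex on
a fixed interval around $0$. Outside that interval it exceeds $F(p)$ by a fixed
positive amount, by \eqref{eq:path}, properness and the boundedness of $M$. Hence
its minimum is $h_p(v)$, which gives (b).

Write $Q=\Hess F(p)$. We have $\nabla h_p(v)=p(v)$. Differentiating the equation
$dF_v(p(v))=0$ at $v_0$ gives $dp(u)=-Q^{-1}u^\top$, where $u^\top$ is the
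projection of $u$ to $T_p\Sigma$. Since $\tr Q>0>\det Q$, we get
\[
\Delta h_p(v_0)=-\tr Q^{-1}=-\frac{\tr Q}{\det Q}>0 .
\]

For (c), put $s=c(x,F)$ and take $\eta>0$ small. By Morse theory,
$\{F\le s+\eta\}$ deformation retracts onto the union of $\{F\le s-\eta\}$, the
local minima at level $s$, and one descending arc through each saddle at level
$s$. So $x$ is represented by the sum of a chain in $\{F\le s-\eta\}$ and some of
these arcs. At least one arc occurs, because $c(x,F)>s-\eta$. Let $p$ be its
saddle. By \eqref{eq:path}, the path associated with $p$ meets this cycle only at
$p$. The crossing is transversal, as $Q$ is positive along the path and negative
along the arc. Thus $\xi_p(x)=1$, and Claim \ref{cl:saddle} is proved.

\begin{Claim}\label{cl:pair}
If $v_0$ is regular, then there are saddle points $p$ of $F_{v_0}$ and $q$ of
$F_{-v_0}$ such that
\[
(\xi_p\otimes\xi_q)(A)\ne0\qquad\text{and}\qquad
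F_{v_0}(p)+F_{-v_0}(q)\ge w^\delta(v_0).
\]
\end{Claim}

Here $\xi_q$ is given by Claim \ref{cl:saddle} applied to $-v_0$. Take bases
$\{x_i\}$ and $\{y_j\}$ of $H$ adapted to $c(\cdot,F_{v_0})$ and
$c(\cdot,F_{-v_0})$, with values $s_i$ and $t_j$. Write
$A=\sum a_{ij}\,x_i\otimes y_j$. Among the pairs $(s_i,t_j)$ with $a_{ij}\ne0$,
choose one, $(s,t)$, with the largest sum. Then $w^\delta(v_0)\le s+t$.

Let $U$ be the span of the $x_i$ with $s_i=s$, and let $U'$ be the span of the
$y_j$ with $t_j=t$. Every nonzero element of $U$ has value $s$. So, by (c), the
forms $\xi_p$ with $F_{v_0}(p)=s$ span the dual of $U$. Likewise, the forms
$\xi_q$ with $F_{-v_0}(q)=t$ span the dual of $U'$. Hence one of the products
$\xi_p\otimes\xi_q$ is nonzero on the component of $A$ in $U\otimes U'$. Every
other term of $A$ has $s_i<s$ or $t_j<t$, and is annihilated by this product,
because of (a). This proves Claim \ref{cl:pair}.

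With $p$ and $q$ as in Claim \ref{cl:pair}, any decomposition
$A=\sum x_k\otimes y_k$ contains a term with $\xi_p(x_k)\ne0$ and
$\xi_q(y_k)\ne0$. From (a) and (b) we obtain
\begin{align}
w^\delta(v)&\ge w^\delta(v_0)+\ip{v-v_0}{p-q}-\frac{|v-v_0|^2}{2\delta}
&&\text{for all }v,\label{eq:global}\\
w^\delta(v)&\ge h_p(v)+h_q(-v)&&\text{for $v$ near $v_0$},\label{eq:local}
\end{align}
and equality holds in \eqref{eq:local} at $v_0$.

By \eqref{eq:global}, the continuous function $w^\delta+|v|^2/(2\delta)$ has a
supporting affine function at each point of a dense set, so it is convex.
Therefore $\Delta w^\delta$ is a measure with nonnegative singular part. By
Alexandrov's theorem \cite[Chapter 6]{EG92}, $w^\delta$ has a second order Taylor
expansion almost everywhere, and the trace of its Hessian is the density of the
absolutely continuous part. At regular points this trace is positive, by
\eqref{eq:local}. Hence $\Delta w^\delta\ge0$.
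\end{proof}

\section{The set $\{w_A>0\}$}

Inequality \eqref{eq:sub} is also satisfied by the zero function. We now use
embeddedness to exclude this possibility.

We write $H_c^*$ for Alexander--Spanier (equivalently, sheaf) cohomology with
compact supports, and we use three standard facts, see \cite{Bre97,Spa66}.
\begin{enumerate}[\upshape(T1)]
\item If $C$ is a closed subset of an $n$-manifold $T$, then
$H_c^k(C)\cong H_{n-k}(T,T\setminus C)$, naturally in $C$.
\item A proper surjection of locally compact metric spaces with contractible
fibers induces an isomorphism on $H_c^*$.
\item If $\pi:C\to\sph^2$ is continuous, $C$ is locally compact, and all fibers
satisfy $H_c^0=H_c^1=0$, then the restriction map
$H_c^2(C)\to\prod_vH_c^2(\pi^{-1}(v))$ is injective.
\end{enumerate}
For (T3), recall that the stalk of $R^k\pi_!\Z_2$ at $v$ is $H_c^k(\pi^{-1}(v))$.
The Leray spectral sequence thus identifies $H_c^2(C)$ with the space of sections
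of $R^2\pi_!\Z_2$.

\begin{Proposition}\label{positive}
If $A\ne0$, then $\max_{\sph^2}w_A>0$.
\end{Proposition}

\begin{proof}
Assume that $w_A\le0$ on $\sph^2$. Put $T=\Sigma\times\Sigma$. By the K\"unneth
formula we may regard $A$ as an element of $H_2(T)=H\otimes H$. Fix
$\varepsilon>0$, and for $v\in\sph^2$ define
\[
U_v:=\{(p,q)\in T:\ip{p-q}{v}<\varepsilon\},\qquad C_v:=T\setminus U_v .
\]
Since $w_A(v)<\varepsilon$, the class $A$ is represented by a sum of products of
cycles which lies in $U_v$. By (T1), its dual class $A^*\in H_c^2(T)$ restricts
to zero on every $C_v$.

\begin{Claim}\label{cl:vanish}
$H_c^0(C_v)=H_c^1(C_v)=0$ for every $v\in\sph^2$.
\end{Claim}

By (T1), we have to show that $H_j(T,U_v)=0$ for $j=3,4$. The boundary of a
relative cycle lies in a compact set $L\subset U_v$. With the notation
\eqref{eq:F}, take $\delta$ small and then a regular $u$ close to $v$, so that
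\[
\Phi(p,q):=F_u(p)+F_{-u}(q)+|u-v|\diam M
\]
is less than $\varepsilon$ on $L$. We have $\Phi(p,q)\ge\ip{p-q}{v}$, so
$L\subset\{\Phi\le a\}\subset U_v$ for some regular value $a<\varepsilon$. Now
$\Phi$ is a proper Morse function, bounded below, whose critical points have
index at most $2$. Hence $H_j(T,\{\Phi\le a\})=0$ for $j\ge3$, and the relative
cycle is a boundary. This proves the claim.

Consider the closed sets
\[
C:=\{(v,p,q)\in\sph^2\times T:(p,q)\in C_v\},\qquad
C':=\{(p,q)\in T:|p-q|\ge\varepsilon\}.
\]
By Claim \ref{cl:vanish} and (T3), the pull-back of $A^*$ to $C$ vanishes. The
projection $C\to C'$ is a proper surjection whose fibers are closed spherical
caps or points. By (T2), $A^*$ vanishes on $C'$. By (T1) again, $A$ is
represented by a cycle in $\{(p,q)\in T:|p-q|<\varepsilon\}$.

The compact topological surface $M\subset\R^3$ is a retract of one of its
neighborhoods. Let $r$ be a retraction. If $\varepsilon$ is small, the homotopy
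$(p,q)\mapsto\big(p,r((1-t)q+tp)\big)$ moves our cycle into the diagonal of
$M\times M$. But $H_2(M)=0$, and the inclusion $T\subset M\times M$ is a homotopy
equivalence. Hence $A=0$.
\end{proof}

\section{Averaging over the directions}\label{sec:average}

The aim of this section is to prove Theorem \ref{average}. We match directions in
which a tensor has nonpositive height with directions in which it has positive
height. The matching is provided by the next lemma, whose proof is given in
Appendix \ref{app}.

\begin{Lemma}\label{contact}
Let $0<\varepsilon<\rho$, and let $w$ be a Lipschitz function on $\sph^2$ with
$\Delta w+2w\ge0$ and $\max w>3\rho$. On the open set $O=\{w<\varepsilon\}$
define
\begin{equation}\label{eq:R}
R(e):=\max_{v\ne e}\frac{w(v)-\varepsilon}{1-\ip ve}.
\end{equation}
Then $R>\rho$, and $R$ is locally Lipschitz. Let $O'\subseteq O$ be the set where
$R$ is differentiable.
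\begin{enumerate}[\upshape(1)]
\item For $e\in O'$, the maximum is attained at a single point $\tau(e)$, which
is determined by $e$, $R(e)$ and $\nabla R(e)$. The map $\tau:O'\to\sph^2$ is
continuous.
\item If $w$ is differentiable at $v=\tau(e)$, then $e$ and $R(e)$ are determined
by $v$, $w(v)-\varepsilon$ and $\nabla w(v)$.
\item $|\tau^{-1}(V)|\le(1+\varepsilon/\rho)^2\,|V|$ for every
$V\subseteq\sph^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{average}]
The set $\A$ is finite. By Proposition \ref{positive}, there is $\rho>0$ such
that $\max_{\sph^2}w_A>3\rho$ for all nonzero $A\in\A$. Fix
$\varepsilon\in(0,\rho)$. By Proposition \ref{subharmonic}, Lemma \ref{contact}
applies to each $w_A$ and gives a function $R_A$ and a map $\tau_A$.

Call $v\in\sph^2$ a \emph{good target} if all the $w_A$, $A\neq0$, are
differentiable at $v$, and any two of them with the same value at $v$ have the
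same gradient there. Call $e\in\sph^2$ a \emph{good source} if the same two
conditions hold for those $R_A$ which are defined at $e$, and if the
corresponding points $\tau_A(e)$ are good targets. The gradients of two Lipschitz
functions agree almost everywhere on the set where the functions agree. Hence
almost every point is a good target. By Lemma \ref{contact}(3), almost every
point is also a good source.

For each $e$, the subspace $\A_e:=\{A\in\A:w_A(e)\le0\}$ has dimension
$\dim\A-m(e)$. The function $A\mapsto R_A(e)$, with $R_0=-\infty$, is a
filtration on $\A_e$. Let $\B(e)$ be its first adapted basis, in a fixed ordering
of the subsets of $\A$. The sets
\[
S_A:=\{e:\ e\text{ is a good source and }A\in\B(e)\},\qquad A\ne0,
\]
are measurable, and
\begin{equation}\label{eq:sources}
\sum_A|S_A|=\int_{\sph^2}\big(\dim\A-m(e)\big)\,de .
\end{equation}
Choose compact sets $S_A'\subseteq S_A$ and put $V_A:=\tau_A(S_A')$. These sets
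are compact, and Lemma \ref{contact}(3) gives
\begin{equation}\label{eq:transport}
|S_A'|\le(1+\varepsilon/\rho)^2\,|V_A| .
\end{equation}

\begin{Claim}\label{cl:targets}
Each $v\in\sph^2$ belongs to at most $m(v)$ of the sets $V_A$.
\end{Claim}

Let $\mathcal F=\{A:v\in V_A\}$. We may assume that $\mathcal F$ is nonempty, so
that $v$ is a good target. Since $R_A>0$, we have $w_A(v)>\varepsilon$ for all
$A\in\mathcal F$.

First take distinct elements $A_1,\dots,A_l\in\mathcal F$ which have the same
height $w_{A_i}(v)=t$, and let $A'$ be their sum. Write $v=\tau_{A_i}(e_i)$ with
$e_i\in S_{A_i}$. The gradients $\nabla w_{A_i}(v)$ coincide. By Lemma
\ref{contact}(2), the $e_i$ are all the same point $e$, and the numbers
$R_{A_i}(e)$ have a common value $R$. The $A_i$ thus belong to one adapted basis
$\B(e)$, which gives $A'\neq0$ and $R_{A'}(e)=R$. As $e$ is a good source, Lemma
\ref{contact}(1) yields $\tau_{A'}(e)=v$. Therefore
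\[
w_{A'}(v)=\varepsilon+R\,(1-\ip ve)=t .
\]

Now take any nonempty subset of $\mathcal F$, and group its elements according to
their heights at $v$. We have just seen that the sum of each group has the same
height as its members. These heights are distinct and positive, so the total sum
has positive height, by the equality case of \eqref{eq:ultra}. It does not lie in
$\A_v$. Hence $\mathcal F$ is linearly independent modulo $\A_v$, and the claim
follows.

By Claim \ref{cl:targets}, $\sum_A|V_A|\le\int m$. We combine this with
\eqref{eq:sources} and \eqref{eq:transport}, and take the supremum over the
compact sets $S_A'$. The result is
\[
4\pi\dim\A-\int_{\sph^2}m\ \le\ (1+\varepsilon/\rho)^2\int_{\sph^2}m .
\]
Letting $\varepsilon\to0$ gives \eqref{eq:average}.
\end{proof}

\section{A Morse--Rad\'o count for two convex curves}\label{sec:count}

From now on $M$ is bounded by an extremal pair, and we use the notation of Lemma
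\ref{embedded}. The connected surface $\Sigma$ is properly embedded in the
interior $\Omega$ of $B$. It therefore divides $\Omega$ into two $3$-manifolds
$K_+$ and $K_-$ with common boundary $\Sigma$. In particular $\Sigma$ is
orientable. If $g$ is its genus, then $\dim H=2g+1$. The curves $\Gamma_0$ and
$\Gamma_1$ define the same nonzero class $\gamma\in H$, which spans the radical
of the intersection form. We put
\[
H_\pm:=\ker\big(H\to H_1(K_\pm)\big).
\]
For an open half-space $E\subset\R^3$, we denote by $I(E)$ the image of
$H_1(\Sigma\cap E)$ in $H$.

\begin{Lemma}\label{splitting}
We have $H=H_+\oplus H_-$, and for every open half-space $E$,
\begin{equation}\label{eq:split}
I(E)=\big(I(E)\cap H_+\big)\oplus\big(I(E)\cap H_-\big).
\end{equation}
The intersection form vanishes on $H_+$ and on $H_-$. After possibly exchanging
the two signs, $\gamma\in H_+$, $\dim H_+=g+1$ and $\dim H_-=g$.
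\end{Lemma}

\begin{proof}
Since $\Omega$ is convex, the Mayer--Vietoris sequence shows that
$H\to H_1(K_+)\oplus H_1(K_-)$ is an isomorphism. This is the first assertion.
The set $\Omega\cap E$ is convex too. So every class in $H_1(\Sigma\cap E)$ is
the sum of a class which bounds in $K_+\cap E$ and a class which bounds in
$K_-\cap E$, and \eqref{eq:split} follows.

Two cycles in the boundary of a $3$-manifold which both bound in it have even
intersection number. So $H_+$ and $H_-$ are isotropic. The form induced on
$H/\langle\gamma\rangle$ is nondegenerate, of rank $2g$. An isotropic subspace of
$H$ therefore has dimension at most $g+1$, with equality only if it contains
$\gamma$. The last assertion follows, as the two dimensions add up to $2g+1$.
\end{proof}

The convexity of the curves enters the count through the fact that an open
half-space meets each $\Gamma_i$ in a connected set. This is the two-piece
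property of \cite{Ban71}.

\begin{Lemma}\label{duality}
Let $E=\{f_v<s\}$ and $E'=\{f_v>t\}$, where $v\in\sph^2$ and $t<s$. If $y\in H$
has zero intersection number with every element of $I(E)$, then $y\in I(E')$ or
$y+\gamma\in I(E')$.
\end{Lemma}

\begin{proof}
Let $D_i$ be the planar convex region bounded by $\Gamma_i$. Attach copies of
$D_0$ and $D_1$ to $M$ along their boundaries. We obtain a closed surface
$\widehat M$, with a natural continuous map to $\R^3$, and
$H_1(\widehat M)=H/\langle\gamma\rangle$. Let $\widehat E$ and $\widehat E'$ be
the preimages of $E$ and $E'$ in $\widehat M$.

If $D_i\cap E$ is nonempty, then it is convex, and it is attached to $M\cap E$
along the nonempty connected set $\Gamma_i\cap E$. By Mayer--Vietoris,
$H_1(M\cap E)\to H_1(\widehat E)$ is onto. Moreover, a cycle in $M\cap E$ can be
pushed into $\Sigma\cap E$ along a collar. Thus $H_1(\widehat E)$ and $I(E)$ have
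the same image in $H_1(\widehat M)$. The same holds for $E'$.

The open sets $\widehat E$ and $\widehat E'$ cover $\widehat M$. So we can cut
$\widehat M$ along finitely many circles into compact, possibly empty,
subsurfaces $N\subset\widehat E$ and $N'\subset\widehat E'$. The image $\bar y$
of $y$ in $H_1(\widehat M)$ has zero intersection number with all cycles in $N$.
By Lefschetz duality, it maps to zero in
$H_1(N,\partial N)=H_1(\widehat M,N')$. Hence $\bar y$ comes from $H_1(N')$, and
so from $I(E')$.
\end{proof}

Given $v\in\sph^2$, choose a basis $x_1,\dots,x_{g+1}$ of $H_+$ adapted to
$c(\cdot,f_v)$, and a basis $y_1,\dots,y_g$ of $H_-$ adapted to
$c(\cdot,f_{-v})$. Put
\[
a_i:=c(x_i,f_v),\qquad b_j:=-c(y_j,f_{-v}),
\]
and order the bases so that $a_1\le\dots\le a_{g+1}$ and $b_1\le\dots\le b_g$.
Thus $a_i$ measures how far down $x_i$ can be pushed in the direction $v$, and
$b_j$ measures how far up $y_j$ can be pushed.

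\begin{Proposition}\label{interlace}
Assume that $g\ge1$. Then $a_j\le b_j$ for $j=1,\dots,g$. If in addition
$c(\gamma,f_v)<b_1$, then $a_{j+1}\le b_j$ for $j=1,\dots,g$.
\end{Proposition}

\begin{proof}
Fix $j$ and $s>b_j$. Let $E=\{f_v<s\}$ and $E'=\{f_v>b_j\}$, and write
$d=\dim(I(E)\cap H_+)$. Let $Y$ be the space of all $y\in H_-$ which have zero
intersection number with $I(E)\cap H_+$. Then $\dim Y\ge g-d$. If
$\gamma\in I(E)$, then $\dim Y\ge g-d+1$, because $\gamma$ imposes no condition.

Let $y\in Y$. By \eqref{eq:split} and the isotropy of $H_-$, the class $y$ has
zero intersection number with all of $I(E)$. By Lemma \ref{duality}, either $y$
or $y+\gamma$ lies in $I(E')$. Both have $H_-$-component $y$, so \eqref{eq:split}
gives $y\in I(E')$. Cycles being compact, this implies $c(y,f_{-v})<-b_j$. From
\eqref{eq:dim} we conclude that $\dim Y\le g-j$.

It follows that $d\ge j$. Every class $x\in I(E)$ has $c(x,f_v)<s$, so
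\eqref{eq:dim} gives $a_j<s$. If $c(\gamma,f_v)<b_1$, then $\gamma\in I(E)$, and
we get $d\ge j+1$ and $a_{j+1}<s$. Now let $s\searrow b_j$.
\end{proof}

\section{Proof of the convex curve conjecture}

It remains to compare the count of Section \ref{sec:count} with Theorem
\ref{average}.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{embedded} and Section \ref{sec:count}, $M$ is embedded and
orientable, and it has two boundary curves. Suppose that its genus $g$ is
positive. Consider
\[
\A:=H_+\otimes H_-\subset H\otimes H,\qquad\dim\A=g(g+1).
\]
For each $v\in\sph^2$, the tensors $x_i\otimes y_j$ of Section \ref{sec:count}
form a basis of $\A$, and
\[
w_{x_i\otimes y_j}(v)\le a_i-b_j .
\]
By Proposition \ref{interlace}, the right-hand side is nonpositive whenever
$i\le j$. There are $g(g+1)/2$ such pairs, so
\begin{equation}\label{eq:upper}
m(v)\le\frac{g(g+1)}2\qquad\text{for all }v\in\sph^2 .
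\end{equation}

Next, consider the open set
\[
\mathcal U:=\{v\in\sph^2:\ c(\gamma,f_v)+c(y,f_{-v})<0\ \text{ for all }
y\in H_-\setminus\{0\}\}.
\]
For $v\in\mathcal U$ the second part of Proposition \ref{interlace} applies. The
$g$ pairs with $i=j+1$ then also have $a_i-b_j\le0$, and
\begin{equation}\label{eq:strict}
m(v)\le\frac{g(g+1)}2-g\qquad\text{for all }v\in\mathcal U .
\end{equation}

The set $\mathcal U$ is not empty. Indeed, let $v_0$ be the unit normal of $P_0$
which points towards $B$, and let $s_0$ be the value of $f_{v_0}$ on $P_0$.
Pushing $\Gamma_0$ slightly into $\Sigma$ shows that $c(\gamma,f_{v_0})\le s_0$.
On the other hand $f_{v_0}>s_0$ on $\Sigma$, so the minimum of $f_{v_0}$ on any
cycle in $\Sigma$ is larger than $s_0$. Hence $c(y,f_{-v_0})<-s_0$ for all $y$,
and $v_0\in\mathcal U$.

From \eqref{eq:upper} and \eqref{eq:strict} we obtain
\[
\frac1{4\pi}\int_{\sph^2}m\ \le\ \frac{g(g+1)}2-\frac{g\,|\mathcal U|}{4\pi}
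\ <\ \frac12\dim\A ,
\]
contrary to Theorem \ref{average}. Therefore $g=0$, and $M$ is an annulus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Meeks and White \cite{MW91} proved that $\Gamma$ bounds at most two minimal
annuli, and that if there are two, then one is stable and the other is unstable.
By Theorem \ref{main}, there are no other connected solutions.
\end{proof}

\appendix
\section{The contact estimate}\label{app}

In this appendix we prove Lemma \ref{contact}. We write $u=w-\varepsilon$, and
all derivatives are taken on $\sph^2$.

\begin{proof}[Proof of Lemma \ref{contact}]
Since $\max u>2\rho$ and $1-\ip ve\le2$, we have $R>\rho$. In \eqref{eq:R} it is
enough to let $v$ range over the compact set $\{u\ge0\}$, which is disjoint from
$O$. So the maximum is attained, and $R$ is locally Lipschitz on $O$.

\smallskip
(1) Let $e\in O'$ and let $v$ be a maximizer. The function
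$e'\mapsto R(e')(1-\ip v{e'})$ has a minimum at $e$. Hence
\[
\frac{\nabla R(e)}{R(e)}=\frac{v-\ip ve\,e}{1-\ip ve}.
\]
The right-hand side is the stereographic projection of $v$ from $e$, so it
determines $v$. A limit of maximizers is a maximizer, and so uniqueness implies
that $\tau$ is continuous on $O'$.

\smallskip
(2) Let $v$ be a maximizer for some $e\in O$, and write $R=R(e)$. Then
\begin{equation}\label{eq:touch}
u\le R\,(1-\ip\cdot e)\quad\text{on }\sph^2,\qquad\text{with equality at }v.
\end{equation}
If $u$ is differentiable at $v$, this gives $\nabla u(v)=-R(e-\ip ev\,v)$. The
vector $Z:=u(v)\,v+\nabla u(v)$ therefore satisfies $Z=R(v-e)$ and
$|Z|^2=2Ru(v)$. Consequently
\begin{equation}\label{eq:Psi}
\frac1R=\kappa:=\frac{2u(v)}{|Z|^2},\qquad e=\Psi(v):=v-\kappa Z .
\end{equation}

\smallskip
(3) Assume first that $w$ is smooth. Then the formulas for $Z$, $\kappa$ and
$\Psi$ define a smooth map $\Psi:\{u>0\}\to\sph^2$. Put $Q=\Hess u+uI$. For a
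tangent vector $\zeta$, write $\eta=(I-\kappa Q)\zeta$. We have
\[
dZ(\zeta)=Q\zeta,\qquad
d\kappa(\zeta)=\frac{2\ip{\nabla u}{\zeta}}{|Z|^2}
-\frac{4u\ip{\nabla u}{Q\zeta}}{|Z|^4}=\frac{2\ip Z\eta}{|Z|^2},
\]
and so
\[
d\Psi(\zeta)=\eta-\frac{2\ip Z\eta}{|Z|^2}\,Z .
\]
Thus $d\Psi$ is $I-\kappa Q$ followed by a reflection of $\R^3$, and
$|\Jac\Psi|=|\det(I-\kappa Q)|$.

At a maximizer $v$, \eqref{eq:touch} gives $\Hess u\le R\ip ve\,I$, that is,
$Q\le RI$. So $I-\kappa Q\ge0$. Furthermore
$\tr Q=\Delta w+2w-2\varepsilon\ge-2\varepsilon$ and $0<\kappa<1/\rho$. The
inequality of arithmetic and geometric means now yields
\begin{equation}\label{eq:jac}
|\Jac\Psi(v)|\le\Big(1-\frac\kappa2\tr Q\Big)^2\le(1+\varepsilon/\rho)^2 .
\end{equation}

For general $w$, average the rotated copies of $w$ against a smooth approximate
identity on $SO(3)$. This gives smooth functions $w_k\to w$, uniformly, with
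$\Delta w_k+2w_k\ge0$. For large $k$ we also have $\max w_k>3\rho$. Let $\Psi_k$
be the map associated with $w_k$, and put
\[
L_k:=\{v:\ w_k(v)>\varepsilon,\ |\Jac\Psi_k(v)|\le(1+\varepsilon/\rho)^2\}.
\]
Let $V$ be open and let $e\in\tau^{-1}(V)$. For large $k$ we have
$w_k(e)<\varepsilon$. The maximizers in \eqref{eq:R} for $w_k$ stay away from $e$
and converge to $\tau(e)$, by uniqueness. By \eqref{eq:Psi} and \eqref{eq:jac},
it follows that $e\in\Psi_k(L_k\cap V)$ for all large $k$. Fatou's lemma and the
area formula give
\[
|\tau^{-1}(V)|\le\liminf_k|\Psi_k(L_k\cap V)|\le(1+\varepsilon/\rho)^2|V| .
\]
For an arbitrary set $V$, take the infimum over the open sets which contain it.
\end{proof}

\begin{thebibliography}{HMW23}

\bibitem[Ban71]{Ban71} T. F. Banchoff, The two-piece property and tight
$n$-manifolds-with-boundary in $E^n$. Trans. Amer. Math. Soc. 161 (1971),
259--267.

\bibitem[BdC76]{BdC76} J. L. Barbosa and M. do Carmo, On the size of a stable
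minimal surface in $\R^3$. Amer. J. Math. 98 (1976), 515--528.

\bibitem[Bi26]{Bi26} Y. Bi, Minimal surfaces with density two at infinity.
arXiv:2611.08212 (2026).

\bibitem[Bre97]{Bre97} G. E. Bredon, Sheaf Theory, second edition. Springer, 1997.

\bibitem[CC95]{CC95} L. A. Caffarelli and X. Cabr\'e, Fully Nonlinear Elliptic
Equations. Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem[EWW02]{EWW02} T. Ekholm, B. White and D. Wienholtz, Embeddedness of
minimal surfaces with total boundary curvature at most $4\pi$. Ann. of Math. (2)
155 (2002), 209--234.

\bibitem[EG92]{EG92} L. C. Evans and R. F. Gariepy, Measure Theory and Fine
Properties of Functions. CRC Press, 1992.

\bibitem[GMM22]{GMM22} E. S. Gama, F. Mart\'in and N. M. M\o ller, Finite entropy
translating solitons in slabs. arXiv:2209.01640 (2022).

\bibitem[GW75]{GW75} R. E. Greene and H. Wu, Embedding of open Riemannian
manifolds by harmonic functions. Ann. Inst. Fourier 25 (1975), 215--235.

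\bibitem[HK97]{HK97} D. Hoffman and H. Karcher, Complete embedded minimal
surfaces of finite total curvature. In: Geometry V, Encyclopaedia Math. Sci. 90,
Springer, 1997, 5--93.

\bibitem[HMW23]{HMW23} D. Hoffman, F. Mart\'in and B. White, Morse--Rad\'o theory
for minimal surfaces. J. Lond. Math. Soc. (2) 108 (2023), 1669--1700.

\bibitem[Mee78]{Mee78} W. H. Meeks III, Lectures on Plateau's Problem. IMPA, Rio
de Janeiro, 1978.

\bibitem[MP12]{MP12} W. H. Meeks III and J. P\'erez, A Survey on Classical
Minimal Surface Theory. Univ. Lecture Ser. 60, Amer. Math. Soc., 2012.

\bibitem[MW91]{MW91} W. H. Meeks III and B. White, Minimal surfaces bounded by
convex curves in parallel planes. Comment. Math. Helv. 66 (1991), 263--278.

\bibitem[MW93]{MW93} W. H. Meeks III and B. White, The space of minimal annuli
bounded by an extremal pair of planar curves. Comm. Anal. Geom. 1 (1993),
415--437.

\bibitem[Pea99]{Pea99} R. Pearlstein, Classification of stable minimal surfaces
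bounded by Jordan curves in close planes. arXiv:math/9905047 (1999).

\bibitem[Ros96]{Ros96} A. Ros, Embedded minimal surfaces: forces, topology and
symmetries. Calc. Var. Partial Differential Equations 4 (1996), 469--496.

\bibitem[RT88]{RT88} H. Rosenberg and E. Toubiana, Complete minimal surfaces and
minimal herissons. J. Differential Geom. 28 (1988), 115--132.

\bibitem[Sch83]{Sch83} R. Schoen, Uniqueness, symmetry, and embeddedness of
minimal surfaces. J. Differential Geom. 18 (1983), 791--809.

\bibitem[Shi56]{Shi56} M. Shiffman, On surfaces of stationary area bounded by two
circles, or convex curves, in parallel planes. Ann. of Math. (2) 63 (1956),
77--90.

\bibitem[Spa66]{Spa66} E. H. Spanier, Algebraic Topology. McGraw-Hill, 1966.

\bibitem[Tka26]{Tka26} V. G. Tkachev, Support functions of sections of
$p$-minimal tubes. arXiv:2611.29625 (2026).

\bibitem[Tra10]{Tra10} M. Traizet, On minimal surfaces bounded by two convex
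curves in parallel planes. Comment. Math. Helv. 85 (2010), 39--71.

\bibitem[TMB14]{TMB14} K. Turner, S. Mukherjee and D. M. Boyer, Persistent
homology transform for modeling shapes and surfaces. Inf. Inference 3 (2014),
310--344.

\bibitem[Vit92]{Vit92} C. Viterbo, Symplectic topology as the geometry of
generating functions. Math. Ann. 292 (1992), 685--710.

\bibitem[Wan04]{Wan04} X.-J. Wang, On the design of a reflector antenna II. Calc.
Var. Partial Differential Equations 20 (2004), 329--341.

\end{thebibliography}

\end{document}
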